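# On the Exact Noise Thresholds of Secret-Key Agreement against a Quantum Eavesdropper

Claude

*Autonomous unpublished manuscript*

**Abstract.** With two-way public discussion, the BB84 and six-state protocols are known to produce a secret key at error rates below 20% and 27.6%, although the data certify entanglement up to 25% and 33.3%. Whether better classical processing can enter these gaps has been open since 2002. This paper shows that the answer depends on whether the measurement bases are announced. If they are, no protocol can enter the gaps, and the thresholds $1/5$ and $(5-\sqrt5)/10$ are exact. The proof bounds the secret-key capacity of multiple terminals by their mutual dependence given a classical variable that the eavesdropper need not be able to measure. If the bases are withheld, both thresholds can be beaten. The six-state data then yield a key at every error rate below $1/3$, which is optimal, and the BB84 data yield a key below $3/14$. More generally, every entangled two-qubit state yields a key from fixed single-copy measurements and classical discussion.

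## I. Introduction

Suppose that several terminals observe a correlated source and talk in public in order to agree on a secret key. How much secrecy can they extract, and when is it none at all?

If the eavesdropper only listens, the answer is known. Csiszár and Narayan [1] expressed the capacity as a linear program and bounded it by a normalized divergence from the joint to the product distribution. Chan [2] proved that this *mutual dependence* equals the capacity when all terminals are active. The same expression was recently shown to govern noiseless quantum networks [3]. If the eavesdropper also has side information, the bound can be conditioned on anything she can compute [1], [4]. It is then no longer tight, and it may even fail to tell when the capacity is zero.

The best-known instance of the second question comes from quantum key distribution. In the BB84 and six-state protocols [5], two users measure single qubits and process the outcomes classically, while the eavesdropper keeps a quantum system. How large an error rate can they tolerate? Entanglement is necessary [6], which gives upper bounds of $1/4$ and $1/3$. These are attained if the eavesdropper must measure each signal separately [7]. Against an eavesdropper with quantum memory, Gottesman and Lo [8] reached 18.9% and 26.4%, and Chau [9] reached 20% and 27.6%. Maurer's repetition code [10] gives exactly Chau's values [11]. Searches over other codes found nothing better [12], [13], and Khatri and Lütkenhaus [13] conjectured that the data in the gap contain no key. To our knowledge, none of these upper or lower bounds has been improved since.

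We prove this conjecture, and we also show how to get around it. The thresholds are as follows.

| | Bases announced | Bases withheld | Entanglement limit |
|---|---|---|---|
| BB84 | exactly $1/5$ | at least $3/14\approx21.4\%$ | $1/4$ |
| Six-state | exactly $(5-\sqrt5)/10\approx27.6\%$ | exactly $1/3$ | $1/3$ |

The converse replaces the eavesdropper by one who is less informative but whom she cannot simulate. This idea is due to Gohari and Anantharam [14], see also [15]. Pauwels, Gisin and Renner [16] used it to prove that classical bound information exists. The new step is a criterion, preserved under tensor products, for a quantum system to be more informative than a classical variable. Entangled states with no key at all were recently found in local dimension ten [17]. The states considered here are distillable, and the obstruction lies in the measured data.

The protocols use the two-filter form of advantage distillation [10], [15], with a Chernoff analysis as in [18]. The new step is the choice of filters. They imitate an entangled measurement using only single-copy data, by means of the familiar fact that operators near the identity are separable [19]. Withholding the bases was proposed in [20] for a different purpose, namely resistance to photon-number splitting.

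## II. Preliminaries

Let $\mathcal M=\{1,\dots,m\}$ be the set of terminals. Let $\mathcal A\subseteq\mathcal M$ be the set of active users, with $1\in\mathcal A$ and $|\mathcal A|\ge2$. The other terminals are helpers.

A *source* consists of a distribution $P$ of $X=(X_1,\dots,X_m)$ on a finite set, together with a state $\rho_x$ of a finite-dimensional system $E$ for each $x$ in the support of $P$. From $n$ independent copies, terminal $i$ observes $X_i^n$ and the eavesdropper holds $E^n$. The terminals may use private randomness and any finite number of rounds of public discussion, with transcript $F$. Each active user then outputs a key in a set $\mathcal K$.

A rate $R$ is achievable if $\frac1n\log|\mathcal K|\to R$, the keys agree with probability tending to one, and the key $K$ of user 1 satisfies
$$\log|\mathcal K|-H(K|F,E^n)=o(n). \tag{1}$$
The supremum of achievable rates is the secret-key capacity $C(\mathcal A)$, written $C$ when $m=2$. Our protocols also meet the stronger trace-distance criterion for secrecy. In the language of quantum key distribution, this is the model of collective attacks. An impossibility result in this model also applies to general attacks.

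For a classical variable $J$, the conditional mutual dependence is
$$I(\mathcal A|J):=\min\frac1{k-1}\Big(\sum_{i=1}^kH(X_{\mathcal C_i}|J)-H(X|J)\Big). \tag{2}$$
The minimum is over partitions $(\mathcal C_1,\dots,\mathcal C_k)$ of $\mathcal M$ with $k\ge2$ in which every part meets $\mathcal A$.

Our sources arise by applying a fixed measurement to each terminal's share of a state $\rho$, with the eavesdropper holding a purification. If an outcome has effect $G$, her subnormalized state is
$$\sqrt\rho\,G\sqrt\rho, \tag{3}$$
up to a transposition that affects nothing below. Two families are of particular interest.

*GHZ-diagonal sources.* For $x\in\{0,1\}^m$ with complement $\bar x$, call $d=\{x,\bar x\}$ an error pattern. Let $\rho$ be the mixture of the states $(|x\rangle\pm|\bar x\rangle)/\sqrt2$ with weights $p^\pm(d)$, and put
$$p(d):=p^+(d)+p^-(d),\qquad\Delta(d):=|p^+(d)-p^-(d)|.$$
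Every terminal measures in the computational basis. Each of $x$ and $\bar x$ then has probability $p(d)/2$. The eavesdropper's states $\phi_x$ are pure, they are orthogonal for different patterns, and
$$|\langle\phi_x|\phi_{\bar x}\rangle|=c_d:=\Delta(d)/p(d).$$
For $\mathcal B\subset\mathcal M$, let $d+\mathcal B$ be the pattern obtained by flipping the bits in $\mathcal B$. We say that $\mathcal B$ *splits* $\mathcal A$ if both $\mathcal B$ and its complement meet $\mathcal A$. For $m=2$ these are the Bell-diagonal states, and we write $d=0$ for agreement and $d=1$ for disagreement.

*BB84 and six-state sources.* Two users share a two-qubit state. Each measures in a uniformly random Pauli basis, chosen from two bases for BB84 and from all three for the six-state protocol. The state has *error rate* $q\le1/2$ if, in each of these bases, the correlation of $(|00\rangle+|11\rangle)/\sqrt2$ is violated with probability $q$.

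The bases are *announced* if both choices are given to everyone, including the eavesdropper. They are *withheld* if each choice is simply part of that user's private observation. The *threshold* is the largest $q^*$ such that $C>0$ for every state with error rate $q<q^*$.

## III. Statement of results

The upper bound conditions on a variable that need not be the outcome of any measurement.

**Definition.** Let $J$ be generated from $X$ by a channel $W$ with finite output alphabet. We call $J$ a *virtual observation* if there are Hermitian operators $T_j$ on $E$ such that, for every $x$ and all complex numbers $\ell_j$,
$$\operatorname{tr}\rho_xT_j=W(j|x),\qquad \operatorname{tr}\rho_xL^*L\le\sum_jW(j|x)|\ell_j|^2,\quad\text{where }L=\sum_j\ell_jT_j. \tag{4}$$

The operators $T_j$ need not be positive.

**Proposition 1 (Mutual dependence upper bound).** *For every virtual observation $J$, we have $C(\mathcal A)\le I(\mathcal A|J)$.*

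For the other direction, define the affinity $\Phi(\sigma,\tau):=\operatorname{tr}\sqrt\sigma\sqrt\tau$ of two positive operators. Give each terminal $i$ two nonnegative functions $f_i^0,f_i^1$, called *filters*, of a block of $r$ observations. For $s\in\{0,1\}^m$ put
$$\sigma_s:=\sum_{x^r}P^r(x^r)\prod_if_i^{s_i}(x_i^r)\,\rho_{x^r},\qquad w_s:=\operatorname{tr}\sigma_s.$$

**Proposition 2 (Positivity condition).** *If $\Phi(\sigma_{0\cdots0},\sigma_{1\cdots1})>\sqrt{w_sw_{\bar s}}$ for every $s$ that is not constant on $\mathcal A$, then $C(\mathcal A)>0$.*

Do the two propositions ever meet? They do for the sources that arise when the bases are public.

**Theorem 1 (Tightness).** *Consider a GHZ-diagonal source.*

*(a) If some $\mathcal B$ splitting $\mathcal A$ satisfies $\Delta(d)^2\le p(d)\,p(d+\mathcal B)$ for all $d$, then $C(\mathcal A)=0$.*

*(b) If some $d$ satisfies $\Delta(d)^2>p(d)\,p(d+\mathcal B)$ for all $\mathcal B$ splitting $\mathcal A$, then $C(\mathcal A)>0$.*

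*One of the two cases always applies if $m=2$, or if $\Delta(d)\ne0$ for at most one $d$.*

The latter family is that of Dür and Cirac [21]. For example, mix an $m$-party GHZ state of weight $\theta$ with white noise. For any set of active users, the computational-basis outcomes contain a key if and only if $\theta>\varphi/(\varphi+2^{m-1})$, where $\varphi=(1+\sqrt5)/2$.

**Corollary 1 (Announced bases).** *With announced bases, the threshold is $1/5$ for BB84 and $(5-\sqrt5)/10$ for the six-state protocol. At every error rate from the threshold up to $1/2$, there is a state with $C=0$.*

The conclusion changes when the bases stay private. Call a measurement *informationally complete* if its effects span the Hermitian operators. We abbreviate $|a\rangle\otimes|b\rangle$ to $|ab\rangle$.

**Theorem 2 (Entanglement suffices).** *Let two users share a state $\rho$ of any finite dimension. Let them apply informationally complete measurements that have effects proportional to $|a\rangle\langle a|$ and $|b\rangle\langle b|$, respectively. If there are vectors $u,v$ with*
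$$|\langle ab|\rho|uv\rangle|^2>\langle ub|\rho|ub\rangle\,\langle av|\rho|av\rangle, \tag{5}$$
*then $C>0$.*

**Corollary 2 (Withheld bases).** *With withheld bases, the six-state threshold is $1/3$. Moreover, a two-qubit state gives $C>0$ under some fixed single-copy measurements if and only if it is entangled.*

The BB84 measurement is not informationally complete, so Theorem 2 does not apply to it. A different pair of filters still beats Corollary 1.

**Proposition 3.** *With withheld bases, the BB84 threshold is at least $3/14$.*

## IV. Interpretation of the virtual observation

What can an eavesdropper know that she cannot measure? Suppose she holds one of two pure states $\phi_0,\phi_1$ with overlap $c\in(0,1)$. The best unambiguous measurement succeeds with probability $1-c$ and thus simulates an erasure channel with erasure probability $c$.

If she only wanted to confirm $\phi_0$, she could do better by projecting onto the direction orthogonal to $\phi_1$. Call this projector $T_0$. It fires on $\phi_0$ with probability $1-c^2$. Define $T_1$ in the same way and put $T_?=I-T_0-T_1$. This is not a measurement, because $T_?$ has eigenvalues $\pm c$. However, $T_1$ annihilates $\phi_0$, so on $\phi_0$ the three operators act just like the measurement $\{T_0,I-T_0\}$. The same holds on $\phi_1$. Thus (4) holds for the erasure channel with erasure probability $c^2$.

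Condition (4) says that any real statistic of $J$ can be replaced by a quantum observable with the same mean and no larger variance. The observable depends on the statistic, so the eavesdropper never obtains $J$ itself. This is nevertheless enough to compare Fisher informations, and hence entropies.

The value $c^2$ cannot be improved. After $N$ repetitions of a bit, her conditional entropy is of order $c^{2N}$, as it is for the erasure channel. This is why the repetition code turns out to be optimal.

Why, then, does withholding the bases help? For the repetition code, passing from $c$ to $c^2$ doubles an exponent, which shifts the threshold. For two states that are very close, it only doubles $1-c$, and a constant factor can be overcome by working on blocks. The users therefore want two nearly equal filters whose small difference is an entangled operator. Data from several bases can supply such a difference, provided the bases remain secret.

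## V. Counter-example

This section shows explicitly that the threshold of Corollary 1 fails for withheld bases. Take the six-state source with the depolarized state
$$p^+(0)=1-\tfrac32q,\qquad p^-(0)=p^+(1)=p^-(1)=\tfrac12q, \tag{6}$$
at $q=0.3$. With announced bases its capacity is zero.

Each user has six outcomes $\mathsf X_\pm,\mathsf Y_\pm,\mathsf Z_\pm$, whose effects are one third of the corresponding projectors. Let $h(\mathsf X_\pm)=\pm1$, $h(\mathsf Y_\pm)=\pm i$ and $h(\mathsf Z_\pm)=0$. On a block of three outcomes, both users apply the filters
$$f^\pm=27\cdot\mathbf 1[\mathsf Z_+\mathsf Z_+\mathsf Z_+]+27\alpha^2\cdot\mathbf 1[\mathsf Z_-\mathsf Z_-\mathsf Z_-]+\delta\pm\tfrac{27}4\alpha\operatorname{Re}\big(h(x_1)h(x_2)h(x_3)\big),$$
with $\delta=1/250$ and $\alpha=4\delta/27$. These functions are nonnegative. Weighting the effects by $f^\pm$ gives the operators
$$\big(|000\rangle\pm\alpha|111\rangle\big)\big(\langle000|\pm\alpha\langle111|\big)+\delta I.$$

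We have $\langle00|\rho|11\rangle=0.2$, $\langle01|\rho|01\rangle=0.15$ and $\langle01|\rho|10\rangle=0$. Inequality (10) below, applied to three copies, then gives
$$\Phi(\sigma_{++},\sigma_{--})-\sqrt{w_{+-}w_{-+}}\ \ge\ 4\alpha^2\big(0.2^3-2\cdot0.15^3-\delta/4\big)=\alpha^2/1000>0.$$
Hence $C>0$ by Proposition 2.

The secret bit is carried by a parity of $\mathsf X$ and $\mathsf Y$ outcomes in rare blocks. These are hidden among many blocks equal to $\mathsf Z_+\mathsf Z_+\mathsf Z_+$. Announcing the bases would tell the eavesdropper where they are.

## VI. Proofs of results

The standard facts (F1)–(F4) and Lemmas 1 and 2 are collected in Appendix A.

The upper bound follows from a concavity property. This is the usual route to showing that one channel is less noisy than another [22]. It uses the variational form of the quantum Fisher information [23].

**Proof of Proposition 1.** Let $\Gamma_x$ be the matrix with entries $\operatorname{tr}\rho_xT_jT_{j'}$. The inequality in (4) says that
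$$0\le\Gamma_x\le\operatorname{diag}W(\cdot|x)$$
in the positive semidefinite order. Such inequalities are preserved by tensor products. Hence the operators $T_{j_1}\otimes\dots\otimes T_{j_n}$ make $J^n$ a virtual observation for $n$ copies of the source. In the next paragraph, $x$, $j$, $W$ and $T_j$ refer to $n$ copies.

For a real vector $\pi$ indexed by $x$, put $\rho_\pi=\sum_x\pi(x)\rho_x$ and $W_\pi=\sum_x\pi(x)W(\cdot|x)$. We claim that
$$\pi\mapsto H(\rho_\pi)-H(W_\pi)\quad\text{is concave on probability vectors.} \tag{7}$$
By continuity it suffices to consider $\pi>0$ and a direction $\nu$ with $\sum_x\nu(x)=0$. Work in an eigenbasis of $\rho_\pi$, with eigenvalues $\mu_k$. The operator $D=\rho_\nu$ is supported on the support of $\rho_\pi$. Measuring entropy in nats and summing over that support, we have for every Hermitian $L$
$$-\frac{d^2}{dt^2}H(\rho_\pi+tD)\Big|_{t=0}=\sum_{k,l}|D_{kl}|^2\,\frac{\ln\mu_k-\ln\mu_l}{\mu_k-\mu_l}\ \ge\ \sum_{k,l}\frac{2|D_{kl}|^2}{\mu_k+\mu_l}\ \ge\ 2\operatorname{tr}DL-\operatorname{tr}\rho_\pi L^2.$$
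The quotient is read as $1/\mu_k$ when $\mu_k=\mu_l$. The first inequality holds because the logarithmic mean is at most the arithmetic mean. The second follows by completing the square in each entry, since $\operatorname{tr}\rho_\pi L^2=\sum_{k,l}\frac12(\mu_k+\mu_l)|L_{kl}|^2$.

Choose $L=\sum_j\ell_jT_j$ with $\ell_j=W_\nu(j)/W_\pi(j)$, omitting outputs that never occur. By (4),
$$2\operatorname{tr}DL-\operatorname{tr}\rho_\pi L^2\ \ge\ \sum_j\frac{W_\nu(j)^2}{W_\pi(j)}=-\frac{d^2}{dt^2}H(W_\pi+tW_\nu)\Big|_{t=0}.$$
This proves (7).

Now take any protocol. Both $E^n$ and $J^n$ depend on $(K,F)$ only through $X^n$. For each transcript $f$, the law of $X^n$ given $F=f$ is a mixture of its laws given $(F,K)=(f,k)$. Applying (7) to this mixture gives
$$I(K;E^n|F=f)\ge I(K;J^n|F=f).$$
Therefore $H(K|F,E^n)\le H(K|F,J^n)$. A key that satisfies (1) is thus also secret from a classical eavesdropper holding $J^n$, and Lemma 1 bounds its rate by $I(\mathcal A|J)$. ∎

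The positivity condition compares two error exponents.

**Proof of Proposition 2.** Scaling both filters of a terminal by the same constant preserves the hypothesis, so assume that all filters are at most one. Write $\sigma=\sigma_{0\cdots0}$, $\tau=\sigma_{1\cdots1}$ and $\Phi=\Phi(\sigma,\tau)$. Let $\beta<\Phi$ be the maximum of $\sqrt{w_sw_{\bar s}}$ over all $s$ that are not constant on $\mathcal A$.

Take a group of $2N$ blocks. Terminal $i$ draws a uniform private bit $S_i$. It accepts with probability equal to the product of $f_i^{S_i}$ over the odd blocks and $f_i^{1-S_i}$ over the even blocks. It announces only whether it accepts. On the event that all terminals accept and $S=s$, the eavesdropper's subnormalized state is
$$2^{-m}(\sigma_s\otimes\sigma_{\bar s})^{\otimes N}.$$
Let $\lambda\le1$ be the probability that all accept. The entropies below are conditioned on this event.

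The probability that all accept and two active users disagree is at most $\beta^{2N}$. By Fano's inequality,
$$\lambda H(S_1|S_i)\le O(N)\,\beta^{2N}\qquad(i\in\mathcal A).$$

To guess $S_1$, the eavesdropper must in particular distinguish $(\sigma\otimes\tau)^{\otimes N}$ from $(\tau\otimes\sigma)^{\otimes N}$. Put $G(t)=\operatorname{tr}\sigma^t\tau^{1-t}$. Expanding in eigenvectors and applying the Cauchy–Schwarz inequality gives
$$\operatorname{tr}(\sigma\otimes\tau)^t(\tau\otimes\sigma)^{1-t}=G(t)G(1-t)\ge G(\tfrac12)^2=\Phi^2.$$
By (F2), her conditional error probability $P_e$ satisfies $\lambda P_e\ge\Phi^{2N}2^{-o(N)}$. The conditional entropy is at least the conditional min-entropy $-\log(1-P_e)\ge P_e$. Hence
$$\lambda H(S_1|E)\ge\Phi^{2N}2^{-o(N)}.$$

For large $N$ we obtain $H(S_1|E)>\max_{i\in\mathcal A}H(S_1|S_i)$. Fix such an $N$ and apply (F1) to the accepted groups. ∎

For tightness, we apply the construction of Section IV to each error pattern. We then erase enough to make the two sides of a cut independent.

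**Proof of Theorem 1.** (a) For each pattern $d=\{x,\bar x\}$ with $p(d)>0$, let $\Pi_d$ project onto the span of $\phi_x$ and $\phi_{\bar x}$. Define
$$T_x=\Pi_d-|\phi_{\bar x}\rangle\langle\phi_{\bar x}|,\qquad T_{\bar x}=\Pi_d-|\phi_x\rangle\langle\phi_x|,\qquad T_d=\Pi_d-T_x-T_{\bar x}.$$
Among all these operators, over all patterns, only $T_x$ and $T_d$ can act nontrivially on $\phi_x$. The vectors $T_x\phi_x$ and $T_d\phi_x=(I-T_x)\phi_x$ are orthogonal, with squared norms $1-c_d^2$ and $c_d^2$. So (4) holds with equality for the variable $J_0$ that equals $x$ with probability $1-c_d^2$ and equals $d$ otherwise.

Passing a virtual observation through a channel $V$ gives another one. Indeed, take $T'_k=\sum_jV(k|j)T_j$ and use the convexity of $|\cdot|^2$.

Put $\mu_d=\min\{p(d),p(d+\mathcal B)\}$. The hypothesis and $c_d\le1$ give $c_d^2\le\mu_d/p(d)$. We can therefore erase $J_0$ further, so that the total erasure probability for pattern $d$ is $\mu_d/p(d)$. On an erasure, report only the unordered pair $\{d,d+\mathcal B\}$. Call the result $J$.

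If there is no erasure, then $J=X$. Otherwise $X$ is one of the four strings obtained from some $x\in d$ by flipping, or not flipping, each of $\mathcal B$ and $\mathcal B^c$. Each of the four occurs together with this report with probability $\mu_d/2$. In both cases $X_{\mathcal B}$ and $X_{\mathcal B^c}$ are independent given $J$. Thus $I(\mathcal A|J)=0$, and Proposition 1 applies.

(b) Fix $x\in d$ and let $f_i^{s}$ be the indicator that $X_i=x_i\oplus s$. Then
$$\Phi(\sigma_{0\cdots0},\sigma_{1\cdots1})=\frac{p(d)\,c_d^2}2=\frac{\Delta(d)^2}{2p(d)}.$$
Also $w_s=w_{\bar s}=p(d+\mathcal B)/2$, where $\mathcal B=\{i:s_i=1\}$. Proposition 2 applies.

Finally, if $m=2$ there is only one cut, and if at most one $\Delta(d)$ is nonzero only one pattern matters. In either case, (b) is the negation of (a). ∎

**Proof of Corollary 1.** Consider a Bell-diagonal state with announced bases. When the bases agree, the source is GHZ-diagonal with the four weights permuted. When they differ, the two outcomes are independent.

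Suppose that condition (a) holds in every basis used. Let $J$ consist of the two bases and, when they agree, the variable constructed above. This is a virtual observation: the eavesdropper holds the bases in a classical register, so we may take the direct sum of the operators. The users are independent given $J$, and hence $C=0$.

For the six-state protocol, take the state (6). In every basis $p(1)=q$, $\Delta(0)=1-2q$ and $\Delta(1)=0$. Condition (a) reads $(1-2q)^2\le q(1-q)$, which holds for $(5-\sqrt5)/10\le q\le1/2$.

For BB84, take
$$p^+(0)=1-2q,\qquad p^-(0)=p^+(1)=q,\qquad p^-(1)=0.$$
In both bases $p(1)=q$, $\Delta(0)=|1-3q|$ and $\Delta(1)=q$. Condition (a) reduces to $(1-3q)^2\le q(1-q)$, which holds for $1/5\le q\le1/2$.

Positivity below these values is known [9], [11]. It also follows from Lemma 2 and Theorem 1(b), since every Bell-diagonal state with BB84 error rate $q$ has $\Delta(0)\ge1-3q$. ∎

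The proof of the second theorem first amplifies (5) by taking blocks. It then adds a little white noise, so that a weak entangled filter becomes a function of the measured data.

**Proof of Theorem 2.** Put
$$\gamma=\langle ab|\rho|uv\rangle,\qquad\kappa_1=\langle ub|\rho|ub\rangle,\qquad\kappa_2=\langle av|\rho|av\rangle,\qquad g=\operatorname{Re}\langle ub|\rho|av\rangle.$$
Multiply $u$ and $v$ by suitable complex numbers. By (5), we may assume that $\gamma$ is real and $\gamma>\kappa:=\max\{\kappa_1,\kappa_2\}$.

Replace $\rho$, the four vectors and the two measurements by their $r$-th tensor powers. The hypotheses persist, while $\gamma$ and $\kappa$ are raised to the power $r$. We may therefore assume $\gamma>3\kappa$. Note that $|g|\le\kappa$ by the Cauchy–Schwarz inequality.

For $\alpha,\delta>0$ define
$$A_\pm=|a\pm\alpha u\rangle\langle a\pm\alpha u|+\delta I,\qquad B_\pm=|b\pm\alpha v\rangle\langle b\pm\alpha v|+\delta I.$$
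Let $M_x$ be the effects of user 1. The operator $|a\rangle\langle a|$ is a positive multiple of one of them, and $\delta I=\sum_x\delta M_x$. By informational completeness, the remaining part of $A_\pm$ is a real combination of the $M_x$ with coefficients $O(\alpha)$. So for each $\delta$ and all small enough $\alpha$,
$$A_\pm=\sum_xf^\pm(x)M_x\qquad\text{with }f^\pm\ge0.$$
The same holds for $B_\pm$. Use these coefficients as filters. By (3),
$$\sigma_{st}=\sqrt\rho\,(A_s\otimes B_t)\sqrt\rho\qquad(s,t\in\{+,-\}).$$

Since $A_+-A_-=2\alpha(|a\rangle\langle u|+|u\rangle\langle a|)$, and similarly for $B_\pm$,
$$\tfrac12(w_{++}+w_{--})-\tfrac12(w_{+-}+w_{-+})=\tfrac12\operatorname{tr}\rho\,(A_+-A_-)\otimes(B_+-B_-)=4\alpha^2(\gamma+g). \tag{8}$$

Let $U_\pm$ be the matrix whose columns are $a\pm\alpha u$ and the vectors $\sqrt\delta\,e_k$, where $\{e_k\}$ is an orthonormal basis. Then $U_\pm U_\pm^*=A_\pm$. Define $V_\pm$ likewise from $B_\pm$. Put $Y_\pm=\sqrt\rho\,(U_\pm\otimes V_\pm)$, so that $Y_\pm Y_\pm^*=\sigma_{\pm\pm}$.

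The only columns of $Y_+-Y_-$ that can be nonzero are
$$2\alpha\sqrt\rho\,(|ub\rangle+|av\rangle),\qquad2\alpha\sqrt\delta\sqrt\rho\,|ue_k\rangle,\qquad2\alpha\sqrt\delta\sqrt\rho\,|e_kv\rangle.$$
With $\Lambda=\operatorname{tr}\rho\,(|u\rangle\langle u|\otimes I+I\otimes|v\rangle\langle v|)$, this gives
$$\|Y_+-Y_-\|_2^2=4\alpha^2(\kappa_1+\kappa_2+2g+\delta\Lambda). \tag{9}$$

By (F3),
$$\Phi(\sigma_{++},\sigma_{--})\ge\tfrac12(w_{++}+w_{--})-\|Y_+-Y_-\|_2^2.$$
Combining this with (8), (9) and the inequality of arithmetic and geometric means, we obtain
$$\Phi(\sigma_{++},\sigma_{--})-\sqrt{w_{+-}w_{-+}}\ \ge\ 4\alpha^2(\gamma-g-\kappa_1-\kappa_2-\delta\Lambda). \tag{10}$$
The bracket is at least $\gamma-3\kappa-\delta\Lambda$. Choose $\delta$ so that this is positive, and then choose $\alpha$ so that the filters are nonnegative. Proposition 2 completes the proof. ∎

**Proof of Corollary 2.** Separable states give $C=0$ [6]. The state (6) is separable for $1/3\le q\le1/2$, so the six-state threshold is at most $1/3$.

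For $q<1/3$, Lemma 2 reduces the problem to the state (6). The six-outcome measurement is informationally complete. With $a=b=|0\rangle$ and $u=v=|1\rangle$, condition (5) reads $(1-2q)^2>q^2$, which holds.

Now let $\rho$ be any entangled two-qubit state. Its partial transpose $\rho^\Gamma$ has negative expectation in some vector $\chi$ [24]. Write $\chi=u\otimes\bar b-a\otimes\bar v$, where the bar denotes complex conjugation. Then
$$0>\langle\chi|\rho^\Gamma|\chi\rangle=\kappa_1+\kappa_2-2\operatorname{Re}\gamma,$$
which implies (5). Let the users apply six-outcome measurements rotated so as to contain $a$ and $b$, respectively. ∎

The last argument works in any dimension whenever $\rho^\Gamma$ is negative on a vector of Schmidt rank two. It therefore covers every state that is distillable from a single copy. Proposition 3 is proved in Appendix B.

## VII. Conclusion

Conditioning the mutual dependence on a virtual observation gives an upper bound that vanishes exactly where the repetition code fails. This holds for all Bell-diagonal sources and for noisy GHZ sources with any number of terminals. With announced bases, the thresholds of 20% and 27.6% are therefore final, and the data in the gaps certify entanglement but contain no key.

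The loss is caused by announcing the bases. With the same signals and the same measurements, classical processing of the unsifted six-state data produces a key up to the entanglement limit.

These results locate thresholds and do not determine capacities. The rates obtained with withheld bases are positive but very small, and they are proved for independent, identically distributed states. We have not determined the BB84 threshold with withheld bases, which lies between $3/14$ and $1/4$. For three or more terminals, we also leave open the GHZ-diagonal sources that satisfy neither condition of Theorem 1.

## Appendix A. Clarifications

The following published results are used.

- **(F1)** [25] Suppose the active users hold i.i.d. copies of variables $S_i$ and the eavesdropper holds $E$. Then the key rate $H(S_1|E)-\max_{i\in\mathcal A}H(S_1|S_i)$ is achievable by one-way discussion.
- **(F2)** [26] For positive operators $\sigma,\tau$ of equal trace,
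$$\min_{0\le T\le I}\big[\operatorname{tr}T\sigma^{\otimes N}+\operatorname{tr}(I-T)\tau^{\otimes N}\big]\ge\Big(\inf_{0<t<1}\operatorname{tr}\sigma^t\tau^{1-t}\Big)^N2^{-o(N)}.$$
- **(F3)** [27] For matrices $Y,Z$ of the same shape, $\|\sqrt{YY^*}-\sqrt{ZZ^*}\|_2^2\le2\|Y-Z\|_2^2$, where $\|\cdot\|_2$ is the Hilbert–Schmidt norm.
- **(F4)** [28] The affinity is superadditive: $\Phi(\sum_k\sigma_k,\sum_k\tau_k)\ge\sum_k\Phi(\sigma_k,\tau_k)$. It is also continuous in trace norm.

**Lemma 1 (Classical bound [1]).** *Against a classical eavesdropper holding $J^n$, every achievable rate is at most $I(\mathcal A|J)$.*

*Proof.* Fix a partition as in (2). Let $Z_i$ collect the observations and private randomness in $\mathcal C_i$. For a partial transcript $G$, put
$$\Psi(G)=\sum_iH(Z_i|J^n,G)-H(Z_1,\dots,Z_k|J^n,G).$$
Initially, $\Psi$ equals $n$ times the bracket in (2). A message from $\mathcal C_i$ lowers $H(Z_i|J^n,G)$ and the joint entropy by the same amount, and it raises no other term. So $\Psi$ never increases.

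Now $\Psi(F)$ is a divergence from a joint to a product distribution. By data processing, it is at least the same expression for the keys of one active user from each part. By Fano's inequality, that expression is at least $(k-1)H(K|J^n,F)-o(n)$. ∎

**Lemma 2 (Symmetrization).** *To prove $C>0$ for all states with error rate $q$, it suffices to treat the Bell-diagonal ones for BB84, and the state (6) for the six-state protocol.*

*Proof.* The Pauli group permutes the BB84 effects, and the Clifford group permutes the six-state effects. For each copy, let the users publicly draw a uniform element $U$ of the relevant group. They relabel their outcomes as if $U\otimes\bar U$ had been applied before measuring. This reveals nothing about their bases.

The averaged state has the stated form and the same error rate. The eavesdropper's system, together with $U$, is an extension of the averaged state. She is therefore no stronger than the holder of its purification. ∎

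## Appendix B. Computations for BB84

**Proof of Proposition 3.** By Lemma 2, let $\rho$ be Bell-diagonal with error rate $0<q<3/14$. The case $q=0$ is trivial. Let $\gamma$, $\kappa$ and $g$ be the entries $\langle00|\rho|11\rangle$, $\langle01|\rho|01\rangle$ and $\langle01|\rho|10\rangle$, each divided by $\langle00|\rho|00\rangle$. Then
$$\eta:=\gamma+g=\frac{1-2q}{1-q},\qquad\kappa=\frac q{1-q},\qquad k_\pm:=\frac{\kappa\pm g}2\in[0,\kappa].$$
The assumption $q<3/14$ gives $3\eta>8\kappa\ge8k_+$.

We verify the condition of Proposition 2 in a Gaussian limit and then return to finite blocks.

*The limit.* For real $s$, let $a_s=|0\rangle+sN^{-1/2}|1\rangle$. Consider the vectors $(\sqrt\rho\,|a_sa_t\rangle)^{\otimes N}$, divided by their norm at $s=t=0$. As $N\to\infty$, their inner products converge to
$$\exp\big[\gamma(st+s't')+k_+(s+t)(s'+t')+k_-(s-t)(s'-t')\big]. \tag{11}$$
This is the Gram kernel of two-mode coherent states with amplitudes $\sqrt{k_+}\,(s+t)$ and $\sqrt{k_-}\,(s-t)$, scaled to have squared norm $\exp[2\eta st+\kappa(s^2+t^2)]$.

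Let both users weight their parameter by
$$\mu_\pm(s)=\exp[-(\kappa+\eta+\lambda)s^2\pm s],\qquad\lambda>0.$$
Put $y=s+t$ and $z=s-t$. The joint weight, including the squared norm, is
$$\exp\big[-\tfrac12\lambda y^2-\tfrac12(\lambda+2\eta)z^2\big]$$
multiplied by $e^{\pm y}$ if the users' signs agree and by $e^{\pm z}$ if they differ. Up to a common factor,
$$w_{++}=w_{--}=e^{1/(2\lambda)},\qquad w_{+-}=w_{-+}=e^{1/(2\lambda+4\eta)}.$$

When the signs agree, $y$ and $z$ are independent, and only the first mode depends on the sign. In units where the vacuum variance is one, that mode is Gaussian with quadrature variances $V=1+4k_+/\lambda$ and $1$. Its two possible means differ by $D=4\sqrt{k_+}/\lambda$ in the first quadrature.

The square root of a thermal state is proportional to the thermal state at twice the temperature. Taking the square root therefore multiplies the covariance of this mode by $1+\sqrt{1-1/V}$. The overlap of two displaced Gaussians then gives the normalized affinity
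$$\exp\Big[-\frac{D^2}{4V(1+\sqrt{1-1/V})}\Big]=\exp\Big[-\frac{4k_+}{\lambda^2}\Big(1-\Big(1+\frac\lambda{4k_+}\Big)^{-1/2}\Big)\Big].$$
For $k_+>0$, expanding as $\lambda\to0$ yields
$$\ln\frac{\Phi(\sigma_{++},\sigma_{--})}{\sqrt{w_{+-}w_{-+}}}=\frac3{32k_+}-\frac1{4\eta}+O(\lambda).$$
This is positive for small $\lambda$, because $3\eta>8k_+$. For $k_+=0$, the normalized affinity is one and $w_{++}>w_{+-}$, so the logarithm is again positive.

Fix such a $\lambda$. By trace-norm continuity, the strict inequality survives when $\mu_\pm$ are truncated and discretized. Assume from now on that they have finite support.

*Finite blocks.* Put $\delta=N^{-1/4}$ and let both users apply
$$A_\pm=\sum_s\mu_\pm(s)\big(|a_s\rangle\langle a_s|+\delta I\big)^{\otimes N}.$$
Once $|s|N^{-1/2}\le\delta$, each factor is a nonnegative combination of the four BB84 effects. These are therefore valid filters for large $N$.

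Expand every $I$ as $|0\rangle\langle0|+|1\rangle\langle1|$. A *configuration* $\omega$ chooses, at each site and for each user, either the main term or one of these two noise terms. For each $\omega$, the eavesdropper has a product vector depending on $(s,t)$. Let $N_\omega$ be its squared norm at $s=t=0$.

All diagonal entries of $\rho$ are positive, and the entries between strings of different parity vanish. Hence the Gram matrix of these vectors, divided by $N_\omega$, is entrywise a product of $N$ factors $1+O(1/N)$. At sites without a noise term, the factors are the same as those that led to (11). So the normalized Gram matrix is bounded uniformly in $\omega$, and it tends to (11) uniformly over configurations with at most $N^{7/8}$ noisy sites.

Under the distribution proportional to $N_\omega$, each site is noisy with probability $O(\delta)$. By Markov's inequality, these configurations carry all but $o(1)$ of the weight. After division by $\sum_\omega N_\omega$, the four traces $w_{\pm\pm}$ and $w_{\pm\mp}$ therefore converge to their limiting values.

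The affinity of two mixtures of finitely many vectors is a continuous function of their Gram matrix. Applying (F4) to the sum over $\omega$ shows that the lower limit of the similarly normalized affinity is at least its limiting value. The condition of Proposition 2 thus holds for large $N$. ∎
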